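\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title[Linearity over the integers]{Residually finite tubular groups and 3-manifold groups are linear over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
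Wise proved that every residually finite tubular group embeds in $\SL_n(\Z[u])$, where $u$ is an indeterminate. We prove that every such group embeds in $\SL_n(\Z)$ for some $n$, and we extend this to virtually abelian vertex groups of any rank at least two. In particular, Gersten's group embeds in $\SL_{25}(\Z)$. The main tool is a combination theorem that turns an integral representation of a graph of groups, subject to a condition at each vertex, into a faithful integral representation. It also shows that the fundamental group of every compact $3$-manifold embeds in some $\SL_n(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{linear} if it embeds in $\GL_n$ of a field, and \emph{$\Z$-linear} if it embeds in $\GL_n(\Z)$, for some $n$. Since $\GL_n(\Z)$ embeds in $\SL_{n+1}(\Z)$, one may equally use special linear groups. A \emph{tubular group} is the fundamental group of a finite graph of groups with vertex groups $\Z^2$ and edge groups $\Z$.

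Call a graph of groups \emph{primitive} if its vertex groups are free abelian and each edge group is a maximal cyclic subgroup of the vertex group at each of its ends. The distinct subgroups of a vertex group that arise in this way are its \emph{slopes}. A group with a given splitting is \emph{virtually primitive} if the induced splitting of some finite-index subgroup is primitive.

\subsection*{Previous results}
Hoda, Wise and Woodhouse \cite{HWW} proved that a tubular group is residually finite if and only if it is virtually primitive. Wise \cite{W1} proved that these conditions are equivalent to linearity, and to the existence of an embedding in $\SL_n(\Z[u])$. In particular he embedded Gersten's group
\[
\langle a,b,x,y\mid [a,b]=1,\ x^{-1}ax=ab,\ y^{-1}ay=ab^{-1}\rangle
\]
in $\SL_6(\Z[u])$. Linearity over $\Z$ was known for virtually special groups \cite{HW} and for certain HNN extensions, roses and stars of abelian groups \cite{MRV,Roses}. Gersten's group does not embed in a CAT(0) group \cite{Gersten}, so it is not virtually special.

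The situation for $3$-manifolds is similar. Work of Agol, Liu, Przytycki and Wise \cite{Agol,Liu,PW} reduced both linearity and $\Z$-linearity to the case of closed non-geometric graph manifolds without a nonpositively curved metric; see \cite{AFW}. Wise \cite{W2} and, independently, Wu and Ye \cite{WY} recently proved that these remaining groups are linear. Wise works over $\Q[u]$ and remarks that $\Z[u]$ can be achieved. Wu and Ye work over fields of rational functions.

The faithfulness proofs in \cite{W1,W2,WY} use leading coefficients, as in Shalen \cite{Shalen}, and so need a transcendental parameter. In general such a parameter cannot be removed. For example, the elementary matrices in $\SL_3(\Z[u])$ generate a finitely generated group containing the additive group $\Z[u]$, whereas abelian subgroups of $\GL_n(\Z)$ are finitely generated.

\subsection*{New results}

\begin{maintheorem}\label{A}
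Let $G$ be the fundamental group of a finite graph of groups in which each edge group is virtually $\Z$ and each vertex group is virtually $\Z^r$, for some $r\ge2$ depending on the vertex. For instance, $G$ may be any tubular group. The following are equivalent:
\begin{enumerate}
\item $G$ is residually finite;
\item $G$ is virtually primitive;
\item $G$ is linear;
\item $G$ embeds in $\SL_n(\Z)$ for some $n$.
\end{enumerate}
A primitive tubular group with at most $d$ slopes at each vertex, where $d\ge2$, embeds in $\SL_{2d^2+d+4}(\Z)$. In particular, Gersten's group embeds in $\SL_{25}(\Z)$.
\end{maintheorem}

This strengthens \cite[Thm.~1]{W1} by replacing $\Z[u]$ with $\Z$ and by enlarging the class of groups. The dimension is greater than Wise's dimension $2d$ over $\Z[u]$, and we do not claim that it is optimal.

\begin{maintheorem}\label{B}
The fundamental group of every compact connected $3$-manifold embeds in $\SL_n(\Z)$ for some $n$.
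\end{maintheorem}

In particular, residually finite tubular groups and compact $3$-manifold groups embed as discrete subgroups of $\SL_n(\R)$.

Both theorems follow from one criterion. A \emph{$G$-lattice} is a free abelian group $V$ of finite rank with a linear action of $G$, not necessarily faithful. Its dual is $V^*=\operatorname{Hom}(V,\Z)$.

\begin{definition}
Let $C\le H\le G$. A $G$-lattice $V$ \emph{detects $C$ in $H$} if there are finitely many pairs $(\xi_i,\eta_i)\in V\times V^*$, with every $\xi_i$ and $\eta_i$ fixed by $C$, such that for $h\in H$,
\[
h\in C\quad\Longleftrightarrow\quad \eta_i(h\xi_i)=0\ \text{ for all } i.
\]
\end{definition}

\begin{maintheorem}\label{C}
Let $G$ act without inversions on a tree $T$, with finitely many orbits of edges, and let $K$ be the kernel of the action. Suppose that
\begin{enumerate}
\item[(i)] for each vertex $v$ and each edge $e$ at $v$, some $G$-lattice detects $G_e$ in $G_v$;
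\item[(ii)] $K$ acts faithfully on some $G$-lattice.
\end{enumerate}
Then $G$ is $\Z$-linear.
\end{maintheorem}

Detection of edge groups by matrix coefficients appears in Douba--Tsouvalas \cite[Thm.~2.1]{DT1}, Wise \cite{W1} and Wu--Ye \cite[\S2]{WY}, where it gives linearity after adjoining indeterminates. Theorem~\ref{C} keeps the ring $\Z$. Its special case of free products is due to Danciger, Gu\'eritaud and Kassel \cite[Cor.~1.10]{DGK}.

The idea is to square the detecting coefficients. They then become nonnegative on \emph{all} pairs of edges of $T$, including distant pairs about which the hypotheses say nothing. We bend the resulting representation by one integral reflection for each edge. Nonnegativity prevents cancellation in a product of these reflections, as in the Tits--Vinberg theory of linear reflection groups \cite{Vinberg}. This replaces the leading-coefficient argument.

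We write $[a,b]=aba^{-1}b^{-1}$. We use freely that $\Z$-linearity passes to subgroups, to finite direct products and, by inducing representations, to finite-index overgroups.

\section{Reflections along a tree}

Edges are unoriented in this section.

\begin{proposition}\label{reflect}
Let $G$ act on a tree $T$ and let $W$ be a $G$-lattice. Let $e\mapsto w_e\in W$ and $e\mapsto\psi_e\in W^*$ be $G$-equivariant maps on the set of edges. Suppose that $\kappa(e,f)=\psi_e(w_f)$ satisfies
\begin{enumerate}
\item[(a)] $\kappa(e,e)=0$ for all $e$;
\item[(b)] $\kappa(e,f)\ge0$ for all $e,f$;
\item[(c)] $\kappa(e,f)\ge1$ if $e$ and $f$ are distinct and share a vertex.
\end{enumerate}
Fix a vertex $p$. There is a homomorphism $\rho\colon G\to\GL(W\oplus\Z)$ whose kernel consists of the elements acting trivially on both $T$ and $W$, and such that
\[
\det\rho(g)=(-1)^{\dist(p,gp)}\det(g|_W).
\]
\end{proposition}

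\begin{proof}
Let $\sigma$ be the action of $G$ on $W\oplus\Z$ that is trivial on the second summand. For each edge $e$ put
\[
x_e=(w_e,1),\qquad \varphi_e(w,t)=6\psi_e(w)-2t,\qquad R_e(y)=y+\varphi_e(y)\,x_e .
\]
By (a), $\varphi_e(x_e)=-2$. Hence $R_e$ is an integral involution of determinant $-1$. Equivariance gives $\sigma(g)R_e\sigma(g)^{-1}=R_{ge}$. Let $y_0=(0,-1)$, a vector fixed by $\sigma(G)$.

\smallskip
\emph{Claim. If $e_1,\dots,e_n$ is a geodesic edge path with $n\ge1$, then $R_{e_n}\cdots R_{e_1}y_0\ne y_0$.}
\smallskip

Put $y_i=R_{e_i}y_{i-1}$ and $a_i=\varphi_{e_i}(y_{i-1})$, so that $y_i=y_{i-1}+a_ix_{e_i}$. Then
\[
y_i=\Bigl(\sum_{j\le i}a_jw_{e_j},\ t_i\Bigr),\qquad t_i=-1+\sum_{j\le i}a_j .
\]
Thus $a_1=2$ and, for $1\le i<n$,
\begin{equation}\label{rec}
a_{i+1}=6\sum_{j\le i}a_j\,\kappa(e_{i+1},e_j)-2t_i .
\end{equation}
Suppose that $a_1,\dots,a_i$ are positive and each is at least twice its predecessor. Then $t_i<2a_i$. By (b) every term of the sum in \eqref{rec} is nonnegative, and by (c) the term with $j=i$ is at least $a_i$. Therefore
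\[
a_{i+1}\ge 6a_i-4a_i=2a_i .
\]
By induction all the $a_i$ are at least $2$. So $t_n\ge1$, while $t_0=-1$. This proves the claim.

For vertices $v,v'$ let $R(v,v')=R_{f_1}\cdots R_{f_n}$, where $f_1,\dots,f_n$ is the geodesic from $v$ to $v'$. Since $T$ is a tree and the $R_e$ are involutions,
\[
R(v,v')R(v',v'')=R(v,v'').
\]
Also $\sigma(g)R(v,v')\sigma(g)^{-1}=R(gv,gv')$. Define
\[
\rho(g)=R(p,gp)\,\sigma(g).
\]
Then $\rho(g)\rho(h)=R(p,gp)R(gp,ghp)\sigma(gh)=\rho(gh)$. The determinant is as stated, and an element acting trivially on $T$ and $W$ lies in $\ker\rho$.

Conversely, let $\rho(g)=I$. Then $R(p,gp)y_0=y_0$. The claim, applied to the geodesic from $gp$ to $p$, gives $gp=p$. Hence $\sigma(g)=I$, and so $\kappa(e,ge)=\psi_e(gw_e)=\kappa(e,e)=0$ for every edge $e$. By (c), if $g$ fixes a vertex then it fixes every edge at that vertex. As $g$ fixes $p$, it fixes all of $T$.
\end{proof}

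\begin{proposition}\label{square}
Let $G$, $T$ and $K$ be as in the first sentence of Theorem~\ref{C}. Suppose that one $G$-lattice $V$ of rank $s$ detects $G_e$ in $G_v$ for every incident pair $(v,e)$, each time with at most $k$ pairs $(\xi_i,\eta_i)$, where $k\ge1$. Then there is a homomorphism
\[
\rho\colon G\to\GL_n(\Z),\qquad n=\tfrac12ks(s+1)+4,
\]
whose kernel consists of the elements of $K$ acting on $V$ as $\pm I$. If $G$ acts on $V$ with determinant one, then $\rho(G)\le\SL_n(\Z)$.
\end{proposition}

\begin{proof}
Let $T'$ be the barycentric subdivision of $T$. An edge of $T'$ is an incident pair $\epsilon=(v,e)$, and its stabilizer is $G_e$. Number the orbits of edges of $T'$, and let $\iota(\epsilon)\in\Z$ be the number of the orbit of $\epsilon$.

For one edge $\epsilon$ in each orbit choose detecting pairs $(\xi_{\epsilon,i},\eta_{\epsilon,i})$, $1\le i\le k$, adding zero pairs if necessary. These are fixed by the stabilizer of $\epsilon$, so the choice extends equivariantly to all edges of $T'$. Put
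\[
\kappa(\epsilon,\epsilon')=\sum_{i=1}^k\eta_{\epsilon,i}(\xi_{\epsilon',i})^2+\bigl(\iota(\epsilon)-\iota(\epsilon')\bigr)^2 .
\]
This function is integer valued and satisfies (a) and (b).

To check (c), let $\epsilon\ne\epsilon'$ share a vertex. If they lie in different orbits, the last term is positive. Otherwise $\epsilon'=h\epsilon$ for some $h\in G$. As there are no inversions, the shared vertex is not a midpoint. So it is a vertex $v$ of $T$, and $\epsilon=(v,e)$ with $h\in G_v\setminus G_e$. By detection, some $\eta_{\epsilon,i}(\xi_{\epsilon',i})=\eta_{\epsilon,i}(h\xi_{\epsilon,i})$ is nonzero. This proves (c).

Let $S\subset V\otimes V$ be the lattice of symmetric tensors, which has rank $s(s+1)/2$. Let $W=S^{\oplus k}\oplus\Z^3$, with trivial action on $\Z^3$. Define
\begin{align*}
w_\epsilon&=\bigl(\xi_{\epsilon,1}^{\otimes2},\dots,\xi_{\epsilon,k}^{\otimes2},\ 1,\ \iota(\epsilon),\ \iota(\epsilon)^2\bigr),\\
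\psi_\epsilon(A_1,\dots,A_k,a,b,c)&=\sum_i\eta_{\epsilon,i}^{\otimes2}(A_i)+\iota(\epsilon)^2a-2\iota(\epsilon)b+c .
\end{align*}
These maps are equivariant and $\psi_\epsilon(w_{\epsilon'})=\kappa(\epsilon,\epsilon')$. Apply Proposition~\ref{reflect} to $T'$, taking for $p$ a vertex of $T$.

An element $g$ acts trivially on $W$ exactly when $g\xi=\pm\xi$ for every $\xi\in V$, that is, when $g|_V=\pm I$. This gives the kernel. Finally, $\dist(p,gp)$ is even in $T'$, and $\det(g|_S)=\det(g|_V)^{s+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose a detecting lattice for each of the finitely many orbits of incident pairs, and let $V$ be their direct sum. Proposition~\ref{square} gives an integral representation with kernel contained in $K$. Its direct sum with the lattice in (ii) is faithful.
\end{proof}

We will need the following known result, which now has a short proof.

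\begin{corollary}[{\cite[Cor.~1.10]{DGK}}]\label{free}
A free product of two $\Z$-linear groups is $\Z$-linear.
\end{corollary}

\begin{proof}
Embed both factors in one $\GL_n(\Z)$. The free product then acts on $\Z^n\oplus\Z$, trivially on the last summand. The pairs $\xi=(e_j,1)$, $\eta=(e_i^*,-\delta_{ij})$ give $\eta(h\xi)=h_{ij}-\delta_{ij}$. So they detect the trivial subgroup in each factor. Apply Theorem~\ref{C} to the Bass--Serre tree, for which $K=1$.
\end{proof}

\section{Proof of Theorem~\ref{A}}

In rank two, the vertex lattices in the next proof are those of Wise \cite[\S2]{W1}.

\begin{lemma}\label{lattice}
Let $G$ be the fundamental group of a finite primitive graph of groups whose vertex groups have finite ranks at least two. Suppose there are at most $d$ slopes at each vertex, where $d\ge2$. Then there is a $G$-lattice $V$ such that
\begin{enumerate}
\item $G$ acts with determinant one;
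\item each vertex group acts faithfully by unipotent matrices;
\item $V$ detects each edge group in each adjacent vertex group.
\end{enumerate}
If all vertex groups have rank two, then $V$ has rank $2d$ and each detection uses one pair.
\end{lemma}

\begin{proof}
Let $r$ be the largest rank of a vertex group. Let $P=\Z[X_1,\dots,X_r]$, and let $P_i$ be its homogeneous part of degree $i$.

\emph{Vertex lattices.}
Fix a vertex $v$ and identify $G_v$ with a direct summand of $P_1$. Choose primitive vectors $c_1,\dots,c_d\in P_1$, distinct up to sign, among which there is a generator of each slope at $v$. Put
\[
\Pi=c_1\cdots c_d,\qquad \Pi_j=\Pi/c_j,\qquad V_v=P_{d-1}\oplus(P_d/\Z\Pi).
\]
By Gauss's lemma $\Pi$ and $\Pi_j$ are primitive vectors of $P_d$ and $P_{d-1}$. In particular $V_v$ is free abelian, of rank independent of $v$. Let $h\in G_v$ act by
\[
h\cdot(F,Q)=(F,\ Q+hF).
\]
This is an action by unipotent matrices. If $h\ne0$, then $hP_{d-1}$ has rank at least two, so it is not contained in $\Z\Pi$. Hence the action is faithful.

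\emph{Gluing.}
Let $c=\pm c_j$. Since $c$ is part of a basis of $P_1$, the quotient $P/(c)$ is a polynomial ring over $\Z$. Multiplication by $c$, as a map $P_{d-1}\to P_d/\Z\Pi$, has kernel $\Z\Pi_j$. Its cokernel is $P_d/cP_{d-1}$, which is free abelian.

Choose a basis $\Pi_j,F_1,\dots,F_q$ of $P_{d-1}$. Then $cF_1,\dots,cF_q$ is a basis of the image of this map, and so extends to a basis of $P_d/\Z\Pi$. Therefore every generator of every edge group at $v$ acts on $V_v$, in a suitable integral basis, by
\[
J=\begin{pmatrix}1&0\\1&1\end{pmatrix}^{\oplus q}\oplus I .
\]
This matrix depends only on $r$ and $d$. Its identity block is nonempty, so $J$ commutes with an integral matrix of determinant $-1$.

Choose a maximal subtree of the graph. Working outwards along it, identify all the $V_v$ with one lattice $V$ so that the two actions of each edge group of the subtree agree. For each remaining edge, the two actions of a generator are conjugate in $\GL(V)$, hence in $\SL(V)$. Send its stable letter to a conjugating element of $\SL(V)$. This defines an action of $G$ satisfying (1) and (2).

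\emph{Detection.}
Consider an edge group $\Z c_j\le G_v$. Let $\xi=(\Pi_j,0)$. It is fixed by $c_j$, because $c_j\Pi_j=\Pi$. Let $\eta_1,\dots,\eta_k$ be the coordinates of the map
\[
V_v\longrightarrow P_d/c_jP_{d-1}\cong\Z^k,\qquad (F,Q)\longmapsto Q\bmod c_j .
\]
These are also fixed by $c_j$. For $h\in G_v$, all the $\eta_i(h\xi)$ vanish exactly when $h\Pi_j=0$ in $P/(c_j)$. This ring is a domain in which $c_i\ne0$ for $i\ne j$. So the condition is equivalent to $h\in\Z c_j$, proving (3).

If $r=2$, then $V$ has rank $d+d$ and $k=1$.
\end{proof}

For tubular groups the next lemma is contained in \cite[Thm.~1.1]{HWW}.

\begin{lemma}\label{virtual}
If a group $G$ as in Theorem~\ref{A} is residually finite, then it is virtually primitive.
\end{lemma}

\begin{proof}
The profinite topology on $G$ is Hausdorff, so centralizers of subsets are closed. We use the following consequence.

\smallskip
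$(*)$ \emph{Let $B\le G$, and let $Z\le G$ be a centralizer such that $B\cap Z$ has finite index in $B$. Then some finite-index normal subgroup $N$ of $G$ satisfies $N\cap B\le Z$.}
\smallskip

Indeed, let $b_1,\dots,b_l$ represent the nontrivial left cosets of $B\cap Z$ in $B$. Since $Z$ is closed, we can choose $N$ with $b_i\notin NZ$ for all $i$. Then $N$ meets none of these cosets.

Let $v$ be a vertex of the Bass--Serre tree, and let $A$ be a maximal abelian subgroup of $G_v$ that has finite index. Then $A=G_v\cap Z_G(A)$, and the torsion subgroup of $A$ is finite. By $(*)$ and residual finiteness, there is a finite-index normal subgroup $N$ such that $N\cap G_v$ is free abelian. There are finitely many orbits of vertices, so one $N$ works for all $v$. Replacing $G$ by $N$, we may assume that vertex groups are free abelian of rank at least two and edge groups are infinite cyclic.

Let $e$ be an edge with endpoints $v,w$, and choose $g\in G_w\setminus G_e$. Suppose that $h\in G_v\setminus G_e$ commutes with $g$. Then $g$ fixes the two distinct neighbours $w$ and $hw$ of $v$. So $g$ fixes $v$, contradicting $g\notin G_e$. Since $G_w$ is abelian, it follows that $G_e=G_v\cap Z_G(g)$.

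Let $B$ be the maximal cyclic subgroup of $G_v$ containing $G_e$. By $(*)$ there is a finite-index normal subgroup $N$ with $N\cap B=N\cap G_e$. Again one $N$ works for all pairs $(v,e)$. The group $(N\cap G_v)/(N\cap G_e)$ embeds in $G_v/B$, so it is torsion-free. Thus the splitting of $N$ is primitive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The implication $(4)\Rightarrow(3)$ is clear, $(3)\Rightarrow(1)$ is Mal'cev's theorem that finitely generated linear groups are residually finite \cite{Malcev}, and $(1)\Rightarrow(2)$ is Lemma~\ref{virtual}.

For $(2)\Rightarrow(4)$ we may pass to a finite-index subgroup and assume that the splitting is primitive. Apply Proposition~\ref{square} to the lattice $V$ of Lemma~\ref{lattice}, obtaining $\rho\colon G\to\SL_n(\Z)$. An element of $\ker\rho$ lies in a vertex group and acts on $V$ as $\pm I$. Vertex groups act faithfully by unipotent matrices, so this element is trivial.

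For a primitive tubular group we have $s=2d$ and $k=1$, so $n=2d^2+d+4$. Gersten's group is primitive with the three slopes $\langle a\rangle$, $\langle ab\rangle$, $\langle ab^{-1}\rangle$, giving $n=25$.
\end{proof}

\section{Proof of Theorem~\ref{B}}

Let $\Sigma$ be a compact connected orientable surface of genus $g\ge1$ with $m\ge1$ boundary components, and write
\[
F=\pi_1\Sigma=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_m\mid [a_1,b_1]\cdots[a_g,b_g]=c_1\cdots c_m\rangle .
\]
Call an element $z$ of a group $Q$ a \emph{Heisenberg element} if $z=[A,B]$ for some $A,B\in Q$ that commute with $z$. In that case $[A^n,B]=z^n$ for all $n\in\Z$.

The ingredients of the next two lemmas, namely a Heisenberg group carried by one handle, modular holonomy and cusp vectors, are also used by Wise \cite{W2}. Theorem~\ref{C} allows us to treat one Seifert piece at a time, so we will not need his rational gluing matrices.

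\begin{lemma}\label{extend}
Let $z\in Q$ be a Heisenberg element. Let $\chi_j\colon\langle c_j\rangle\times\langle f\rangle\to\langle z\rangle$, $1\le j\le m$, be homomorphisms that agree on the generator $f$ of an infinite cyclic group. Then they extend to a homomorphism $F\times\langle f\rangle\to Q$.
\end{lemma}

\begin{proof}
Write $\chi_1(c_1)\cdots\chi_m(c_m)=z^n$. Send $a_1$ to $A^n$, $b_1$ to $B$, and the other $a_i,b_i$ to $1$. The surface relation holds, and the image of $f$ is central in $\langle A,B\rangle$.
\end{proof}

\begin{lemma}\label{surface}
There is an $F$-lattice $V$ of rank six that detects each $\langle c_j\rangle$ in $F$, and on which each $c_j$ acts as a Heisenberg element of $\GL(V)$.
\end{lemma}

\begin{proof}
Choose an ideal triangulation of the interior of $\Sigma$, and realize it by gluing ideal hyperbolic triangles without shearing. This gives a complete hyperbolic structure of finite area. Its holonomy preserves the Farey tessellation, so it embeds $F$ in $\PSL_2(\Z)$. As $F$ is free, the holonomy lifts to $\theta\colon F\to\SL_2(\Z)$.

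We have $\theta(c_j)=\varepsilon_ju_j$, with $\varepsilon_j=\pm1$ and $u_j\ne I$ unipotent. Let $\ell_j\in\Z^2$ be a nonzero vector fixed by $u_j$. The stabilizer in $F$ of the line through $\ell_j$ is the cusp group $\langle c_j\rangle$. Hence, for $h\in F$,
\begin{equation}\label{cusp}
\det(\ell_j,\theta(h)\ell_j)=0\quad\Longleftrightarrow\quad h\in\langle c_j\rangle .
\end{equation}

To remove the signs, define $\delta\colon F\to\GL_2(\Z)$ with $\delta(c_j)=\varepsilon_jI$ as follows. If $\prod_j\varepsilon_j=1$, send all $a_i,b_i$ to $I$. Otherwise send $a_1,b_1$ to
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$,
whose commutator is $-I$, and send the other $a_i,b_i$ to $I$. Let $F$ act on $U=\Z^2\otimes\Z^2$ by $\theta\otimes\delta$. Then $c_j$ acts as $u_j\otimes I=I+N_j$, where $N_j^2=0$ and $N_j$ has rank two.

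For $s,t\in\{1,2\}$, the vector $\xi=\ell_j\otimes e_s$ and the covector $\eta=\det(\ell_j,\cdot)\otimes e_t^*$ are fixed by $c_j$, and
\[
\eta(h\xi)=\det(\ell_j,\theta(h)\ell_j)\,\delta(h)_{ts}.
\]
Since $\delta(h)\ne0$, these four pairs detect $\langle c_j\rangle$ by \eqref{cusp}.

Let $V=U\oplus\Z^2$, with trivial action on the second summand. It still detects each $\langle c_j\rangle$. Given $j$, choose an isomorphism $\lambda\colon\Z^2\to N_jU$ and define endomorphisms of $V$ by
\[
\alpha(x,y)=(\lambda y,0),\qquad \beta(x,y)=(0,\lambda^{-1}N_jx).
\]
Then $\alpha^2=\beta^2=\beta\alpha=0$ and $\alpha\beta=N_j\oplus0$. Hence $[I+\alpha,I+\beta]=I+\alpha\beta$. This is the action of $c_j$, and it commutes with $I+\alpha$ and $I+\beta$.
\end{proof}

\begin{proposition}\label{graph}
Let $M$ be a closed orientable irreducible non-geometric graph manifold. Then $\pi_1M$ is $\Z$-linear.
\end{proposition}

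\begin{proof}
We may replace $M$ by a finite cover. By Kapovich--Leeb \cite[Lem.~2.1]{KL}, we may therefore assume the following.
\begin{itemize}
\item $M$ is obtained by gluing pieces $\Sigma_x\times S^1$ along their boundary tori, where each $\Sigma_x$ is orientable of genus at least two, with nonempty boundary.
\item On each gluing torus, the fibres of the two adjacent pieces have intersection number $\pm1$.
\end{itemize}
Since free groups are residually finite, the dual graph has a finite cover with no cycle of length at most four. Pass to the corresponding cover of $M$, to which the pieces lift homeomorphically.

Now $G=\pi_1M$ is the fundamental group of a graph of groups over a finite graph $\Gamma$ without loops, multiple edges, triangles or squares. The vertex groups are $G_x=F_x\times\langle f_x\rangle$, where $F_x=\pi_1\Sigma_x$. The edge groups at $x$ are the subgroups $\langle c_j\rangle\times\langle f_x\rangle$. For an edge $e$ with endpoints $x,x'$, the fibres $f_x,f_{x'}$ form a basis of $G_e\cong\Z^2$.

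We verify the hypotheses of Theorem~\ref{C} for the Bass--Serre tree. The conjugates of $\langle c_j\rangle$ in $F_x$ have trivial intersection, so the kernel $K$ of the action lies in $\langle f_x\rangle$ for every vertex $x$ of the tree. Adjacent fibre subgroups intersect trivially, so $K=1$ and (ii) holds.

For (i), fix a vertex $v$ of $\Gamma$. Let $V$ be the $F_v$-lattice of Lemma~\ref{surface}, and let $z_j\in\GL(V)$ be the action of $c_j$. Letting $f_v$ act trivially gives $\sigma_v\colon G_v\to\GL(V)$. This representation detects in $G_v$ every edge group at $v$. It remains to extend $\sigma_v$ to $G$.

Let $w_j$ be the neighbour of $v$ across the $j$th boundary torus. These vertices are distinct from each other and from $v$. The fibre $f_{w_j}$ lies in the $j$th edge group at $v$, so we can define
\[
y_{w_j}=\sigma_v(f_{w_j})\in\langle z_j\rangle .
\]
Put $y_x=I$ for every other vertex $x$, including $v$. For each edge $e$ with endpoints $x,x'$ define
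\[
\chi_e\colon G_e\to\GL(V),\qquad f_x\mapsto y_x,\quad f_{x'}\mapsto y_{x'} .
\]
As $\Gamma$ has no triangles, at least one of $y_x,y_{x'}$ is trivial, so $\chi_e$ is a homomorphism. For an edge $e$ at $v$, it is the restriction of $\sigma_v$.

Let $x\ne v$. As $\Gamma$ has no triangles or squares, at most one of the $w_j$ is equal or adjacent to $x$. So the maps $\chi_e$, for the edges $e$ at $x$, all take values in a single group $\langle z_j\rangle$. They agree on $f_x$. By Lemma~\ref{extend} they extend to a homomorphism $\sigma_x\colon G_x\to\GL(V)$.

The homomorphisms $\sigma_x$, for all vertices $x$, agree on the edge groups. Sending every stable letter to $I$ therefore extends them to $G$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
A manifold with nonempty boundary is a retract of its double, and we may pass to the orientation cover. So we may assume that the manifold $M$ is closed and orientable. By the prime decomposition and Corollary~\ref{free}, we may assume that $M$ is prime. By geometrization (see \cite{AFW}), one of the following cases occurs.

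If $M$ is hyperbolic, or has a nontrivial JSJ decomposition with a hyperbolic piece, then $\pi_1M$ is virtually special by \cite{Agol} and \cite{PW} respectively. Hence it is $\Z$-linear \cite{HW}; see also \cite[Cor.~1.2]{PW}.

If $M$ is a Sol manifold, then $\pi_1M$ is virtually polycyclic, and polycyclic groups are $\Z$-linear by the Auslander--Swan theorem \cite{Swan}.

If $M$ is Seifert fibred, then a finite cover is an oriented circle bundle over a closed orientable surface. Its fundamental group has an abelian or Heisenberg quotient in which the fibre subgroup embeds. So it embeds in the product of a surface group and a finitely generated nilpotent group, and both factors are $\Z$-linear.

Otherwise $M$ is a non-geometric graph manifold, and Proposition~\ref{graph} applies.
\end{proof}

\section{A further consequence}

For many splittings over abelian subgroups, the detection hypothesis can be verified using traces.

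\begin{corollary}\label{trace}
Let $G$ act without inversions on a tree, with finitely many orbits of edges and with abelian edge stabilizers. Suppose that $\langle G_e,hG_eh^{-1}\rangle$ is not solvable whenever $e$ is an edge at a vertex $v$ and $h\in G_v\setminus G_e$. If some homomorphism $\sigma\colon G\to\GL_n(\Z)$ is injective on every vertex stabilizer, then $G$ is $\Z$-linear.
\end{corollary}

\begin{proof}
Hypothesis (ii) of Theorem~\ref{C} holds because $K$ lies in a vertex stabilizer. For (i), let $C=G_e$. For $\omega\in C*C$ and $h\in G_v$, let $\omega(h)$ be the image of $\omega$ under the homomorphism that is the inclusion on the first factor and conjugation by $h$ on the second. For $\omega$ in the commutator subgroup of $C*C$ put
\[
f_\omega(h)=\tr\sigma(\omega(h))-n .
\]
These functions vanish on $C$. If they all vanish at $h$, then every element of the commutator subgroup of $\sigma\langle C,hCh^{-1}\rangle$ has trace $n$. This subgroup therefore consists of unipotent matrices, and is nilpotent by Kolchin's theorem. So $\langle C,hCh^{-1}\rangle$ is solvable, and $h\in C$. The $f_\omega$ are polynomials in the entries of $\sigma(h)^{\pm1}$. By Hilbert's basis theorem, finitely many of them already have common zero set $C$ in $G_v$.

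Write $\sigma(\omega(h))=\prod_{i=1}^k A_i\,\sigma(h)B_i\sigma(h)^{-1}$ with $A_i,B_i\in\sigma(C)$. Let $G$ act by conjugation on $M_n(\Z)^{\otimes k}$ and trivially on an extra summand $\Z$. Put
\[
\xi=(B_1\otimes\cdots\otimes B_k,\ 1),\qquad
\eta(X_1\otimes\cdots\otimes X_k,\ t)=\tr(A_1X_1\cdots A_kX_k)-nt .
\]
Both are fixed by the abelian group $C$, and $\eta(h\xi)=f_\omega(h)$. A finite direct sum of such lattices thus detects $C$ in $G_v$.
\end{proof}

For example, let $\Gamma$ be a torsion-free $\Z$-linear hyperbolic group and let $C$ be a maximal cyclic subgroup. For $h\notin C$ the group $\langle C,hCh^{-1}\rangle$ is non-elementary, hence not solvable. Applying Corollary~\ref{trace} to the folding map $\Gamma*_C\Gamma\to\Gamma\le\GL_n(\Z)$ shows that the double $\Gamma*_C\Gamma$ is $\Z$-linear. See \cite{DT1,DT2} for results on linearity of doubles over $\R$.

\end{document}
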